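\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newenvironment{proof}{\begin{trivlist}\item[]{\bf Proof:}}{\hfill$\Box$\end{trivlist}}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\Vert#1\Vert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

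\title{Instability of corotating vortex patches\\ and the Saffman--Szeto criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N\geq2$ equal vortex patches that rotate rigidly under the two-dimensional Euler equations. We prove that the family issuing from point vortices becomes linearly and nonlinearly unstable while the patches are still smooth and disjoint. For $N=2$ this is the instability which is held responsible for vortex merger. An explicit sufficient condition is that a boundary particle needs more than eight times the period of the Rankine vortex to go around its patch. For perturbations with $N$-fold symmetry, we show that the unstable eigenvalues are real and are counted exactly by Kelvin's energy criterion, at every amplitude. Up to its first degenerate point, the branch is unstable precisely where the angular impulse increases with the angular velocity, as Saffman and Szeto predicted in 1980. The proofs are not computer-assisted.
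\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{SS}, Saffman and Szeto computed rigidly rotating pairs of equal vortex patches for the Euler equations
\begin{equation}\label{euler}
\pa_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\psi,\qquad \psi=\tfrac1{2\pi}\log|\cdot|*\omega .
\end{equation}
Their family starts from two point vortices and ends, numerically, when the patches touch. They predicted that the pair loses stability before that, at the minimum of its angular impulse. This is the classical explanation of why two like-signed vortices merge when they are close.

We identify $\RR^2$ with $\C$, fix $N\geq2$, and set $\al=e^{2\pi i/N}$.

\begin{defi}\label{def:state}
Let $D_0$ be a smooth Jordan domain of area $\pi$, symmetric about the real axis, with closure in the sector $\{z\neq0:|\arg z|<\pi/N\}$. We call $D=\bigcup_{j=0}^{N-1}\al^jD_0$ a \emph{corotating state} with angular velocity $\Om$ if, for $\omega=1_D$, the function
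\[
\Psi=\psi-\tfrac{\Om}{2}|x|^2
\]
is constant on $\pa D$. The state is \emph{monotone} if $|x|$ is nonincreasing along the upper half of $\pa D_0$, traversed counterclockwise.
\end{defi}

The area is normalized by scaling. We attach to a state the period of its boundary particles in the rotating frame and the angular impulse of one patch,
\[
T=\oint_{\pa D_0}\frac{d\ell}{|\nabla\Psi|},\qquad J=\int_{D_0}|x|^2\,dx.
\]
The period is finite (Section~\ref{sec:notation}), and it equals $4\pi$ for an isolated circular patch. A perturbation is called \emph{symmetric} if it is invariant under rotation by $2\pi/N$. No reflection symmetry is imposed on perturbations.

\vspace{0.4cm}

Let us recall what is known about these solutions. Kamm \cite{Kamm} confirmed the prediction of \cite{SS} numerically, and Dritschel \cite{D85} computed the states and their spectra for $2\leq N\leq8$. See also \cite{D95,LW}. The argument behind the prediction is Kelvin's principle \cite{Kelvin} that a vortex which maximizes the energy at fixed impulse is stable.

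Existence for small, well separated patches was proved by Turkington \cite{Tur}, Wan \cite{Wan88}, Hmidi and Mateu \cite{HM}, and Garc\'ia \cite{Gar}. Stability in the concentrated regime has been studied by comparison with point vortices, see \cite{Wan88} and, in bounded domains, \cite{LWZ}. Garc\'ia and Haziot \cite{GH} continued the pairs globally. Along their curve, either the angular fluid velocity about the center of a patch degenerates or the patches approach each other. Their work does not address stability. To our knowledge, the loss of stability of the corotating pair has not been proved before.

Our results are Theorems~\ref{thm:exis}, \ref{thm:stab} and \ref{thm:turn}. They can be summarized as follows.

\begin{theorem}\label{thm:main}
Let $N\geq2$.
\begin{enumerate}
\item[(i)] There is a path-connected family $\Ccal$ of monotone corotating states, issuing from the regular polygon of point vortices, on which $T$ takes every value in $(4\pi,\infty)$.
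\item[(ii)] Every monotone corotating state with $T>32\pi$ has a positive eigenvalue, and is orbitally unstable in $L^1$ under patch perturbations that are arbitrarily small in every $C^k$. There is $\delta_N>0$ such that this applies to every monotone state in which two patches are at distance less than $\delta_N$.
\item[(iii)] The family $\Ccal$ begins with an analytic arc parametrized by $\Om\in(0,\Om_1)$, where $\Om_1$ is the first value at which the problem with fixed $\Om$ degenerates. A state on this arc is spectrally stable to symmetric perturbations if and only if $dJ/d\Om\leq0$. This holds for small $\Om$. Where $dJ/d\Om>0$, the state is also nonlinearly unstable.
\end{enumerate}
\end{theorem}

Three things are not proved here. First, our stability statements are spectral and concern symmetric perturbations only. Second, we show that $J$ reaches a minimum before $\Om_1$ unless a specific orthogonality occurs at $\Om_1$ (Theorem~\ref{thm:turn}), and we do not exclude that case. Parts (i) and (ii) do not depend on this. Third, we prove that solutions leave the equilibrium, but we do not follow them until they merge.

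\subsection{Main aspects of the proof}

We parametrize the boundary by the time of a fluid particle. This choice is used in four ways.
\begin{itemize}
\item The steady equation becomes a compact perturbation of the identity. Since the velocity is log-Lipschitz, a bound on $T$ alone gives compactness. Degree theory then forces $T$ to be unbounded.
\item The linearized operator becomes $-\pa_\tau(I-K)$, with $K$ a logarithmic potential. On odd functions, $I-K$ is nonnegative by the Perron--Frobenius theorem. The problem is therefore a separable Hamiltonian system, and the number of unstable eigenvalues is a Morse index. The general theory of such systems, and the turning point principle for them, are due to Lin and Zeng \cite{LZ}. It was applied to smooth Euler flows in \cite{LLZ}. We give a direct proof in our setting.
\item The operator $K$ inverts the Laplacian with respect to a measure of mass $T$. The eigenvalue inequality of Karpukhin, Nadirashvili, Penskoi and Polterovich \cite{KNPP} then bounds the index from below in terms of $T$, with no information on the shape of the patch.
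\item Contour dynamics becomes semilinear. An unstable trajectory can be written as a convergent series of exponentials, as in Lyapunov's first method and the parametrization method \cite{CFL}.
\end{itemize}
The overall picture has a precedent in water waves, where stability is exchanged at extrema of the energy \cite{Saf} and the Morse index is unbounded near the extreme wave \cite{Plot}.

\subsection{The stability problem for V-states}

Corotating states are examples of V-states, that is, rigidly rotating patches. Kirchhoff's ellipses are explicit, and their instability is due to Love \cite{Love} at the linear level and to Guo, Hallstrom and Spirn \cite{GHS} at the nonlinear level. Energy methods give stability, under a confinement hypothesis, for Kelvin waves close to the disk \cite{Wan86,CJ}. Global branches of simply connected V-states were constructed in \cite{HMW}, and V-states with corners in \cite{HTZ}.

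The starting point of this paper is the work of Castro, G\'omez-Serrano and Pascual-Caballo \cite{CGP}. They point out the lack of instability results for V-states beyond the ellipses. With a computer-assisted argument, they find an unstable eigenvalue for one large traveling wave of the Burgers--Hilbert equation, which is a quadratic model for a patch boundary. Here we work with the Euler equations themselves and with the corotating family, whose large members are not explicit either.

\subsection{Organization of the paper}

Section~\ref{sec:exis} constructs the family $\Ccal$, assuming a compactness result, Proposition~\ref{prop:compact}. Section~\ref{sec:stab} proves the stability theorems, assuming Propositions~\ref{prop:count} and \ref{prop:period}. These three propositions are established in Sections~\ref{sec:compact} and \ref{sec:spectral}. Appendix~\ref{app:classical} states the classical results that we use, and Appendix~\ref{app:contour} treats the contour operator and its linearization.

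\subsection{Functional setting and notation}\label{sec:notation}

Let $D$ be a corotating state. By Theorem~\ref{thm:rigid}, $0<\Om<\frac12$. Hence $\Delta\Psi=1-2\Om>0$ in $D_0$, and Hopf's lemma gives
\[
U:=\pa_{\mathbf n}\Psi>0\quad\text{on }\pa D_0,
\]
where $\mathbf n$ is the outer normal. The velocity in the rotating frame is $w=u-i\Om x=i\nabla\Psi$. Let $\g:\RR/T\Z\to\pa D_0$ be the solution of $\g_\tau=w(\g)$ that starts at the right intersection of $\pa D_0$ with the real axis. Then $\g(-\tau)=\overline{\g(\tau)}$, and $\Im\g>0$ on $(0,T/2)$.

We write $\ip{\cdot}{\cdot}$ for the product of $L^2(\RR/T\Z)$, and
\begin{gather*}
r=\tfrac12|\g|^2,\qquad Kg(\tau)=-\frac1{2\pi}\int_0^T\log\big|\g(\tau)^N-\g(\tau')^N\big|\,g(\tau')\,d\tau',\\
L=I-K,\qquad A=-\pa_\tau L .
\end{gather*}
The operator $K$ is compact and self-adjoint, preserves parity, and gains one derivative. To a displacement $\xi(\tau)\in\C$ of the curve we associate
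\[
p\xi=\Im(\bar\xi\g_\tau)=U\,\xi\cdot \mathbf n .
\]
By Lemma~\ref{lem:lin}, the linearized Euler equation for symmetric perturbations is $g_t=Ag$, where $g=p\xi$. Since $A$ is a bounded perturbation of $-\pa_\tau$, its spectrum consists of eigenvalues, with smooth eigenfunctions. \emph{Spectral stability} means that none has positive real part.

The variations of the area and of $J$ are $\ip g1$ and $2\ip gr$. We set
\[
X_0=\{g\in L^2\text{ even}:\ip g1=0\},\qquad X=\{g\in X_0:\ip gr=0\},
\]
and we denote by $n_0$ and $n$ the maximal dimensions of subspaces of $X_0$ and of $X$ on which $\ip{Lg}g$ is negative definite. Up to a negative factor, this form is the second variation of the energy at fixed area and impulse. We write $L_0$ for the compression of $L$ to $X_0$.

Finally, $\T=\RR/2\pi\Z$, $\widehat f_0$ is the mean of $f$, and the spaces $H^\sigma$ of complex-valued functions are regarded as real Banach spaces.

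\section{Corotating patch existence}\label{sec:exis}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:exis}
There is a path-connected set $\Ccal$ of monotone corotating states with $T(\Ccal)=(4\pi,\infty)$. It contains an analytic arc, parametrized by small $\ep>0$, along which $D_0-1/\ep$ converges to the unit disk as $\ep\to0$.
\end{theorem}

We write
\[
s=\nu\tau,\qquad \nu=\frac{2\pi}T,\qquad \g=\frac1\ep+\zeta(s),\qquad \widehat\zeta_0=0,\qquad \Om=\ep\beta .
\]
With the operator $V$ of Appendix~\ref{app:contour}, which gives the velocity on the boundary, the equations are
\begin{equation}\label{steady}
\nu\zeta'=R:=V(\zeta,\ep)-i\beta-i\ep\beta\zeta,\qquad
a(\zeta):=\frac12\int_\T\Im(\bar\zeta\zeta')\,ds=\pi .
\end{equation}
They remain meaningful at $\ep=0$. Let
\[
Y=\{\zeta\in H^{7/4}(\T):\ \zeta(-s)=\overline{\zeta(s)},\ \widehat\zeta_0=0\}.
\]
Let $\Ucal\subset Y\times\RR^3$ be the open set of $(\zeta,\nu,\beta,\ep)$ such that $(\zeta,\ep)$ is admissible in the sense of Appendix~\ref{app:contour}, $\nu>0$ and $\zeta(0)>\zeta(\pi)$. On $\Ucal$ we have $R(-s)=-\overline{R(s)}$. Thus \eqref{steady} is equivalent to $F=0$, where
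\[
F=\Big(\zeta-\nu^{-1}\pa_s^{-1}(R-\widehat R_0),\ a(\zeta)-\pi,\ i\widehat R_0\Big)\in Y\times\RR^2 .
\]
By Lemma~\ref{lem:V}, $F$ is analytic and $\pa_s^{-1}(R-\widehat R_0)$ is locally bounded in $H^{9/4}$. So $F$ is locally a compact perturbation of the identity in $(\zeta,\nu,\beta)$. The gain of half a derivative can be iterated. Hence zeros of $F$, and elements of the kernel of $DF$ at a zero, are smooth. We set
\[
Z=F^{-1}(0)\cap\{\ep\geq0\},\qquad x_0=(e^{is},\tfrac12,0,0)\in Z .
\]

The points of $Z$ with $\ep>0$ are exactly the corotating states. Every state gives such a point. Conversely, for such a point the curves $\al^j\g$ are pairwise disjoint. If $\g(\tau)$ lay on a line $e^{ik\pi/N}\RR$ with $1\leq k\leq N-1$, we would have $\g(\tau)=\al^k\g(-\tau)$. So $\g$ avoids these lines, and it lies in the sector $|\arg z|<\pi/N$ or in the opposite one. Its mean $1/\ep$ is positive, so the first case holds. Finally, \eqref{steady} says that $w$ is tangent to $\pa D_0$.

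The main ingredient is that the period is a proper function on $Z$.

\begin{prop}\label{prop:compact}
The only point of $Z$ with $\ep=0$ is $x_0$. Every corotating state satisfies $T\geq4\pi/(1-2\Om)$. For every $T_0$, the set $Z\cap\{T\leq T_0\}$ is a compact subset of $\Ucal$, and on it the distance between different patches is bounded below by a positive constant.
\end{prop}

The proof is given in Section~\ref{sec:compact}.

\begin{lemma}\label{lem:start}
The derivative of $F$ with respect to $(\zeta,\nu,\beta)$ at $x_0$ is invertible.
\end{lemma}

\begin{proof}
It is Fredholm of index zero. Let $(\xi,\dot\nu,\dot\beta)$ be in its kernel, and use Lemma~\ref{lem:lin} for the single patch $\g=e^{is}$, with $\tau=2s$. We have
\[
-\Acal\xi+2\dot\nu\g_\tau+i\dot\beta=0,
\]
and $g=p\xi$ is even with zero mean. Applying $p$ gives $\pa_\tau(Lg-\dot\beta\cos s)=0$. For the disk,
\begin{equation}\label{disk}
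Ke^{iks}=|k|^{-1}e^{iks},\qquad k\neq0 .
\end{equation}
Hence $\dot\beta=0$ and $g$ is a multiple of $\cos s=2\,p(1)$. Therefore $\xi=c+b\g_\tau$, with $c\in\RR$ and $b$ real and odd. Translation invariance gives $\Acal1=0$, so $b_\tau+2\dot\nu=0$. Thus $\dot\nu=0$ and $b=0$. Finally $c=\widehat\xi_0=0$.
\end{proof}

\begin{lemma}\label{lem:odd}
For every corotating state, $Lr_\tau=0$. Let $\mu_1\geq\mu_2\geq\dots$ be the positive eigenvalues of $K$ on odd functions. Then $\mu_1>\mu_2$, and the state is monotone if and only if $\mu_1=1$. In that case $L\geq0$ on odd functions, with kernel spanned by $r_\tau$.
\end{lemma}

\begin{proof}
A rotation of $D$ does not change $\Psi\circ\g$, and $p(i\g)=-r_\tau$. So $Lr_\tau=0$ by Lemma~\ref{lem:lin}. The function $r_\tau$ is odd, and it is nonzero because $r(0)>r(T/2)$.

On odd functions, $K$ acts on $L^2(0,T/2)$ with kernel
\[
\frac1{2\pi}\log\frac{|\g(\tau)^N-\overline{\g(\tau')^N}|}{|\g(\tau)^N-\g(\tau')^N|}.
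\]
This is positive, since $\g^N$ lies in the upper half-plane. By the Perron--Frobenius theorem, $\mu_1$ is simple and its eigenfunction is positive on $(0,T/2)$. By orthogonality, no other eigenfunction has constant sign there. So $\mu_1=1$ if and only if $r_\tau$ has constant sign on $(0,T/2)$, and this sign must be negative.
\end{proof}

We now prove Theorem~\ref{thm:exis}. By Lyapunov--Schmidt reduction, $Z$ is locally homeomorphic to a semianalytic set. It is therefore locally path-connected \cite{Loj}. Let $\Ccal_0$ be the component of $x_0$ in $Z$, which is open and closed in $Z$. By Lemma~\ref{lem:start}, $Z$ is near $x_0$ an analytic arc parametrized by $\ep\geq0$. Hence $\Ccal=\Ccal_0-\{x_0\}$ is path-connected, and it consists of corotating states by Proposition~\ref{prop:compact}.

Suppose that $T$ is bounded on $\Ccal_0$. Then $\Ccal_0$ is compact. It has a bounded open neighborhood $\mathcal O$ such that $\overline{\mathcal O}\subset\Ucal$, $Z\cap\overline{\mathcal O}=\Ccal_0$, and $F$ is a compact perturbation of the identity on $\overline{\mathcal O}$. The Leray--Schauder degree of $F(\cdot,\ep)$ on the slice $\mathcal O_\ep$ is then independent of $\ep\geq0$. It is $\pm1$ at $\ep=0$, by Lemma~\ref{lem:start}, and $0$ for large $\ep$. This is a contradiction. Since $T>4\pi$ on $\Ccal$ and $T\to4\pi$ at $x_0$, we conclude that $T(\Ccal)=(4\pi,\infty)$.

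It remains to prove monotonicity. In the notation of Appendix~\ref{app:contour}, the kernel of $K$ in the variable $s$ is, up to an additive constant,
\begin{equation}\label{kernel}
-\frac1{2\pi\nu}\Big(\log|e^{is}-e^{is'}|+\log|Q\zeta|+\sum_{j=1}^{N-1}\log|P_j|\Big).
\end{equation}
So the compression of $K$ to functions of zero mean is norm-continuous on $Z$, including at $x_0$. At every point of $Z$, the number $1$ is an eigenvalue on odd functions and $\mu_1$ is simple, by Lemma~\ref{lem:odd} or by \eqref{disk}. Hence the closed set $\{\mu_1=1\}$ coincides with the open set $\{\mu_2<1\}$. It contains $x_0$ by \eqref{disk}, so it contains $\Ccal_0$. This proves Theorem~\ref{thm:exis}.

\section{Corotating patch stability}\label{sec:stab}

The first theorem of this section holds for every monotone state, whether or not it belongs to $\Ccal$.

\begin{theorem}\label{thm:stab}
Let $D$ be a monotone corotating state.
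\begin{enumerate}
\item[(a)] The eigenvalues of $A$ with positive real part are real, and their geometric multiplicities add up to $n$.
\item[(b)] If $k\geq1$ is an integer and $T>16\pi k$, then $n\geq k-1$.
\item[(c)] If $n\geq1$, there is a smooth symmetric patch solution $D(t)$ whose boundary, in the rotating frame, converges to $\pa D$ in every $C^k$ as $t\to-\infty$, and such that
\[
\inf_{\theta\in\RR}\big|D(0)\,\triangle\, e^{i\theta}D\big|>0 .
\]
In particular, $D$ is orbitally unstable in $L^1$.
\end{enumerate}
\end{theorem}

\begin{rem}
By Lemma~\ref{lem:odd}, the condition $n=0$ says that the second variation of the energy is nonpositive on all symmetric perturbations that preserve the area and $J$. Thus Kelvin's criterion is necessary, as well as sufficient, for spectral stability in this class.
\end{rem}

The second theorem locates the change of stability.

\begin{theorem}\label{thm:turn}
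There are $\Om_1\in(0,\frac7{16}]$ and an analytic arc in $\Ccal$, parametrized by $\Om\in(0,\Om_1)$ and tending to $x_0$ as $\Om\to0$, with the following properties.
\begin{enumerate}
\item[(a)] On the arc, $L_0$ is invertible, $J'(\Om)<0$ for small $\Om$, and
\[
n=0\ \text{ if }J'(\Om)\leq0,\qquad n=1\ \text{ if }J'(\Om)>0 .
\]
\item[(b)] As $\Om\to\Om_1$, the arc has limit points. Each of them is a state of $\Ccal$ with $\ker L_0\neq\{0\}$.
\item[(c)] If $\ker L_0$ is not orthogonal to $r$ at one of these limit points, then $J$ has a local minimum in $(0,\Om_1)$. The states are spectrally stable up to the first such minimum and unstable immediately after it.
\end{enumerate}
\end{theorem}

Both theorems rest on two propositions, which are proved in Section~\ref{sec:spectral}.

\begin{prop}\label{prop:count}
Let $D$ be monotone. If $\la$ is an eigenvalue of $A$, then $\la^2\in\RR$. Moreover,
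\[
\sum_{\la>0}\dim\ker(A-\la)=n .
\]
\end{prop}

\begin{prop}\label{prop:period}
If $k\geq1$ is an integer and $T>16\pi k$, then $n_0\geq k$.
\end{prop}

Since $X$ has codimension one in $X_0$, these give parts (a) and (b) of Theorem~\ref{thm:stab}.

\subsection{Fixed point argument to prove nonlinear instability}

Here we prove Theorem~\ref{thm:stab}(c). With $\Vcal$ and $\Acal$ as in Appendix~\ref{app:contour}, we look for a curve $\Gamma(\tau,t)$ such that
\begin{equation}\label{contour}
\Gamma_t+\Gamma_\tau=\Vcal(\Gamma).
\end{equation}
The term $\Gamma_\tau$ is tangential. Hence the patches bounded by the curves $\al^j\Gamma$ solve \eqref{euler} in the rotating frame. Let $\Lambda>0$ be the largest real eigenvalue of $A$, let $g\neq0$ be a real eigenfunction, and fix $\sigma\geq2$.

\begin{lemma}\label{lem:resolvent}
There is a smooth $\xi_1$ with $\Acal\xi_1=\Lambda\xi_1$ and $p\xi_1=g$. Moreover,
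\[
\sup_{j\geq2}\norm{(j\Lambda-\Acal)^{-1}}_{H^{\sigma-1/2}\to H^\sigma}<\infty .
\]
\end{lemma}

\begin{proof}
Take $\xi_0=g\,\mathbf n/U$, so that $p\xi_0=g$. By Lemma~\ref{lem:lin}, $p(\Lambda-\Acal)\xi_0=0$. Thus $(\Lambda-\Acal)\xi_0=b\g_\tau$ with $b$ real, and we set $\xi_1=\xi_0-[(\Lambda+\pa_\tau)^{-1}b]\,\g_\tau$.

For $\la\geq\Lambda$, the operator $(\la+\pa_\tau)^{-1}:H^{\sigma-1/2}\to H^\sigma$ is compact and has norm at most $C\la^{-1/2}$. By Lemma~\ref{lem:V}, $G_\la=(\la+\pa_\tau)^{-1}D\Vcal(\g)$ is compact on $H^\sigma$, and $\norm{G_\la}\to0$ as $\la\to\infty$. Since $\la-\Acal=(\la+\pa_\tau)(I-G_\la)$, it suffices to show that $I-G_\la$ is injective for $\la>\Lambda$.

If $G_\la\xi=\xi$, then $\xi$ is smooth and $\Acal\xi=\la\xi$. So $Ap\xi=\la p\xi$, which forces $p\xi=0$. Then $\xi=b\g_\tau$ with $\la b+b_\tau=0$, and $\xi=0$.
\end{proof}

By analyticity,
\[
\Vcal(\g+\xi)=\Vcal(\g)+D\Vcal(\g)\xi+\sum_{m\geq2}\Vcal_m(\xi,\dots,\xi),
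\]
where $\Vcal_m:(H^\sigma)^m\to H^{\sigma-1/2}$ is multilinear with norm at most $C^m$. Let $\mathcal B^\sigma$ be the Banach space of power series $\Xi=\sum_{j\geq1}y^j\xi_j$ with norm $\sum_j\norm{\xi_j}_{H^\sigma}$. Define $\mathcal N(\Xi)=\sum_{m\geq2}\Vcal_m(\Xi,\dots,\Xi)$ by the Cauchy product. It contains only powers $y^j$ with $j\geq2$, and on a small ball
\[
\norm{\mathcal N(\Xi)-\mathcal N(\widetilde\Xi)}_{\mathcal B^{\sigma-1/2}}\leq
C\big(\norm\Xi_{\mathcal B^\sigma}+\norm{\widetilde\Xi}_{\mathcal B^\sigma}\big)\norm{\Xi-\widetilde\Xi}_{\mathcal B^\sigma}.
\]
Let $\mathcal R$ act on the coefficient of $y^j$, $j\geq2$, by $(j\Lambda-\Acal)^{-1}$. By Lemma~\ref{lem:resolvent}, for small $\delta>0$ the map
\[
\Theta\mapsto\mathcal R\,\mathcal N(\delta y\xi_1+\Theta)
\]
is a contraction on the ball of radius $\delta$ in $\mathcal B^\sigma$. The coefficients of its fixed point are determined recursively. They have the form $\delta^j\xi_j$, with $\xi_j$ independent of $\delta$ and $\sigma$. Hence, for each $\sigma$, the series
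\[
\Gamma(\tau,t)=\g(\tau)+\sum_{j\geq1}e^{j\Lambda t}\xi_j(\tau)
\]
converges in $H^\sigma$ when $t$ is sufficiently negative, and it solves \eqref{contour}.

By the theorems of Yudovich and Chemin (see \cite{MB,Chemin}), the corresponding patch solution $D(t)$ is unique, exists for all $t\in\RR$, and has smooth boundary. Suppose that $D(0)$ is a rotation of $D$. By uniqueness, $D(t)$ is then stationary in the rotating frame, and letting $t\to-\infty$ shows that it equals $D$. But
\[
\Psi(\Gamma(\tau,t))=\Psi(\g(\tau))+e^{\Lambda t}g(\tau)+o(e^{\Lambda t}),
\]
so $\Gamma(\cdot,t)$ does not lie on $\pa D$. This is a contradiction. The rotations of $D$ form a compact subset of $L^1$, so $D(0)$ is at a positive distance from them. Taking $D(-t)$, $t\to\infty$, as initial data gives orbital instability.

\subsection{The turning point argument}

In this section we prove Theorem~\ref{thm:turn}. We first show that $L_0$ always has a negative direction.

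\begin{lemma}\label{lem:transl}
For a monotone state, $g=p(1)$ belongs to $X_0$ and $\ip{Lg}g\leq-2\pi\Om$.
\end{lemma}

\begin{proof}
The function $p(1)=\Im\g_\tau$ is even with zero mean, and $p(i)=-\Re\g_\tau$ is odd. Let $\psi_j$ be the stream function of $\al^jD_0$, and let $|c|=1$. Translating $D_0$ by $c$ translates $\al^jD_0$ by $\al^jc$. So Lemma~\ref{lem:lin} gives $Lp(c)=\Phi_c\circ\g$, where
\[
\Phi_c(x)=-\Om\,x\cdot c+\sum_{j=1}^{N-1}\nabla\psi_j(x)\cdot\big((1-\al^j)c\big).
\]
By the divergence theorem,
\[
\ip{Lp(c)}{p(c)}=\int_{D_0}c\cdot\nabla\Phi_c\,dx=-\pi\Om+\sum_{j=1}^{N-1}\int_{D_0}\nabla^2\psi_j\big[(1-\al^j)c,\,c\big]\,dx .
\]
These $\psi_j$ are harmonic in $D_0$, so the last sum changes sign when $c$ is replaced by $ic$. The values at $c=1$ and $c=i$ therefore add up to $-2\pi\Om$. The second is nonnegative by Lemma~\ref{lem:odd}.
\end{proof}

\paragraph{Continuation in $\Om$.}
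Consider $F=0$ with $\beta=\Om/\ep$, as an equation for $(\zeta,\nu,\ep)$ at fixed $\Om$. Its linearization is Fredholm of index zero. An element of the kernel gives a displacement $\xi$ of $\g$ with
\[
\Acal\xi=(\dot\nu/\nu)\g_\tau,\qquad p\xi\in X_0 .
\]
Applying $p$ gives $L_0p\xi=0$. If $L_0$ is invertible, then $\xi=b\g_\tau$ with $b$ odd and $b_\tau=-\dot\nu/\nu$, so the kernel is trivial. Thus, near a state where $L_0$ is invertible, the solutions form a unique analytic arc parametrized by $\Om$.

On any arc parametrized by $\Om$, let $h=p(\pa_\Om\g)\in X_0$. Differentiating the identity $\Psi\circ\g=\text{const}$ gives $Lh=r+\text{const}$. Therefore
\begin{equation}\label{tangent}
J'(\Om)=2\ip hr=2\ip{Lh}h,\qquad X=\{e\in X_0:\ip{Lh}e=0\}.
\end{equation}

\paragraph{The beginning of the arc.}
We have $\int_{D_0}\nabla\Psi=0$, and $\int_{D_0}\nabla\psi_0=0$ by antisymmetry. Along the arc of Lemma~\ref{lem:start}, this reads
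\[
\Om\Big(\frac\pi\ep+O(1)\Big)=\frac{\pi\ep}2\sum_{j=1}^{N-1}\frac1{1-\al^{-j}}+O(\ep^2)=\frac{\pi(N-1)}4\,\ep+O(\ep^2).
\]
So $\Om=\frac{N-1}4\ep^2+O(\ep^3)$, while $\ep^2J=\pi+O(\ep)$. Both are analytic in $\ep$. Hence $\Om$ is a parameter for small $\ep>0$, and $J'(\Om)<0$ there.

As $\ep\to0$, the function $\ep r$ minus its mean converges to $\cos s$. By \eqref{disk} and \eqref{kernel}, $\ip{Le}e\geq\frac14\norm e^2$ on $X$ for small $\ep$. By \eqref{tangent}, the splitting $X_0=X\oplus\RR h$ is orthogonal for the form of $L$, which is negative on $h$. So $L_0$ is invertible and $n_0=1$.

\paragraph{Proof of (a).}
Let $(0,\Om_1)$ be the maximal interval to which the arc continues with $L_0$ invertible. On it $n_0=1$, by continuity. Proposition~\ref{prop:period} gives $T\leq32\pi$, and then Proposition~\ref{prop:compact} gives $\Om_1\leq\frac7{16}$.

If $J'\neq0$, the orthogonal splitting $X_0=X\oplus\RR h$ shows that $n=0$ for $J'<0$ and $n=1$ for $J'>0$. If $J'=0$ and some $e\in X$ had $\ip{Le}e<0$, the form would be nonpositive on the plane spanned by $e$ and $h$. This is impossible for a nondegenerate form of index one. So $n=0$.

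\paragraph{Proof of (b) and (c).}
Since $T\leq32\pi$, limit points exist in $\Ccal_0$. They differ from $x_0$ because $\Om_1>0$. If $L_0$ were invertible at one of them, the arc would continue past $\Om_1$. This proves (b).

Take a sequence on the arc that converges to a limit point. By Lemma~\ref{lem:transl}, the only negative eigenvalue of $L_0$ stays away from zero. So the eigenvalues that tend to zero are positive. If $r_0$ is the projection of $r$ onto $X_0$, then \eqref{tangent} gives $J'=2\ip{L_0^{-1}r_0}{r_0}$. Under the hypothesis of (c), this tends to $+\infty$ along the sequence. As $J$ is analytic and initially decreasing, it has a first local minimum, and (c) follows from (a) and Theorem~\ref{thm:stab}.

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}

Part (i) is Theorem~\ref{thm:exis}. If $T>32\pi$, Theorem~\ref{thm:stab}(b) with $k=2$ gives $n\geq1$, and parts (a) and (c) of that theorem give the linear and nonlinear instability. We take as $\delta_N$ the lower bound for the distance between patches in Proposition~\ref{prop:compact}, with $T_0=32\pi$. This proves (ii). Part (iii) follows from Theorems~\ref{thm:stab} and \ref{thm:turn}.

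\section{Proof of Proposition~\ref{prop:compact}}\label{sec:compact}

\subsection{The case $\ep=0$}

Here $u$ is the velocity of the single patch $D_0$ bounded by $\zeta$, and \eqref{steady} says that $u-i\beta$ is tangent to $\pa D_0$. This field is divergence-free, so its integral over $D_0$ vanishes. Also $\int_{D_0}u=0$, by antisymmetry of the Biot--Savart kernel. Hence $\beta=0$, and $D_0$ is a disk by Theorem~\ref{thm:rigid}. Its radius is $1$, and its boundary particles have angular velocity $\frac12$. The normalizations of $\zeta$ then give $\zeta=e^{is}$ and $\nu=\frac12$.

\subsection{Estimates in terms of the period}

Now let $\ep>0$ and $T\leq T_0$. The positive constants $c,C$ below depend only on $N$ and $T_0$.

\paragraph{Upper bounds.}
We have $\oint U\,d\ell=\int_{D_0}\Delta\Psi=(1-2\Om)\pi$. By the isoperimetric and Cauchy--Schwarz inequalities,
\[
4\pi^2\leq|\pa D_0|^2\leq(1-2\Om)\pi T .
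\]
This proves $T\geq4\pi/(1-2\Om)$. It also gives $c\leq\nu\leq\frac12$ and $|\zeta|\leq C$.

By \eqref{loglip} and $0<\Om<\frac12$, we have $|u|\leq C$ and
\begin{equation}\label{modulus}
|w(x)-w(y)|\leq M(|x-y|)\quad\text{for }|x-y|\leq1,\qquad M(\rho):=C\rho\log\frac e\rho .
\end{equation}
Averaging \eqref{steady} gives $|\beta|\leq C$, and then $|\zeta'|\leq C$. Since $\nu\zeta'=w\circ\g$, it follows from \eqref{modulus} that
\begin{equation}\label{holder}
\norm\zeta_{H^{15/8}}\leq C\norm\zeta_{C^{1,9/10}}\leq C .
\end{equation}

The function $\Re\g$ is positive and Lipschitz with constant $C$. Its oscillation is at least $c$, because $D_0$ has area $\pi$ and bounded diameter. So its mean $1/\ep$ is at least $c$, that is, $\ep\leq C$.

\paragraph{Absence of stagnation.}
Let $x_*\in\pa D_0$ and $U_*=|w(x_*)|$. The diameter of $D_0$ is at least $2$. So the particle that starts at $x_*$ reaches distance $1$ from it within time $T$. At distance $\rho\leq1$ its speed is at most $U_*+M(\rho)$. Therefore
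\[
T_0\geq\int_0^1\frac{d\rho}{U_*+M(\rho)} .
\]
The integral diverges as $U_*\to0$. We conclude that $U\geq c_0$ on $\pa D_0$, with $c_0=c_0(N,T_0)>0$.

\paragraph{Separation.}
Choose $\rho_0\in(0,\frac12)$ with $M(2\rho_0)\leq c_0/4$. Take Cartesian coordinates centered at $x_*$, with the first axis along $w(x_*)$. In the square $[-\rho_0,\rho_0]^2$ we have
\[
w_1\geq\tfrac34c_0,\qquad |w_2|\leq\tfrac13w_1 .
\]
So the trajectory through $x_*$ crosses the square as a graph over $[-\rho_0,\rho_0]$. Also, $\Psi$ is strictly monotone on each vertical segment of the square, since $|\pa_2\Psi|=w_1$. As $\Psi$ takes a single value on all of $\pa D$, the square contains no point of $\pa D$ outside this graph.

Thus different patches are at distance at least $\rho_0$. Moreover, if $|\g(\tau)-\g(\tau')|<\rho_0$, then the distance from $\tau$ to $\tau'$ in $\RR/T\Z$ is at most $\frac4{3c_0}|\g(\tau)-\g(\tau')|$. In the notation of Appendix~\ref{app:contour}, we have shown that
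\begin{equation}\label{separation}
|Q\zeta|\geq c,\qquad |P_j|\geq\ep\rho_0 .
\end{equation}

\subsection{Conclusion}

Take a sequence in $Z\cap\{T\leq T_0\}$. We may assume that $\ep>0$ along it. By \eqref{holder} and the bounds on $\nu,\beta,\ep$, a subsequence converges in $Y\times\RR^3$, and the limit has $\nu>0$. By \eqref{separation}, the limit satisfies $Q\zeta\neq0$, so it is injective and the inequality $\zeta(0)>\zeta(\pi)$ stays strict. If the limiting $\ep$ is positive, then $P_j\neq0$ by \eqref{separation}. If it is zero, then $P_j=1-\al^j\neq0$. So the limit belongs to $\Ucal$, and to $Z$ by continuity of $F$.

\section{Proof of Propositions~\ref{prop:count} and \ref{prop:period}}\label{sec:spectral}

\subsection{The linear operator $A$}

We prove Proposition~\ref{prop:count}. On even functions, consider
\[
B=-\pa_\tau L\pa_\tau,\qquad \ip{Bf}f=\ip{Lf_\tau}{f_\tau}.
\]
It is a self-adjoint first order perturbation of $-\pa_\tau^2$, so it has compact resolvent. By Lemma~\ref{lem:odd}, $B\geq0$ and $\ker B=\operatorname{span}\{1,r\}$. Hence $B$ has an inverse $S$ on $X$, which is compact and positive definite and gains two derivatives. Let $\Pi$ be the orthogonal projection of even functions onto $X$.

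Let $Ag=\la g$, with $\la\neq0$ and $g\neq0$. Write $g=e+o$, with $e$ even and $o$ odd. Then
\begin{equation}\label{split}
\la e=-\pa_\tau Lo,\qquad \la o=-\pa_\tau Le .
\end{equation}
In particular, $e$ determines $o$, and $e\neq0$. The first equation gives $\ip e1=0$ and $\la\ip er=\ip o{Lr_\tau}=0$. So $e$ belongs to the complexification of $X$. Eliminating $o$ gives $\la^2e=-BLe=-B\Pi Le$, that is,
\begin{equation}\label{pencil}
(\Pi L+\la^2S)e=0 .
\end{equation}
Pairing with $\bar e$ shows that $\la^2$ is real.

Conversely, let $e\in X$ solve \eqref{pencil} with $\la>0$. Then $e=\Pi Ke-\la^2Se$ is smooth, and $o=-\la^{-1}\pa_\tau Le$ gives a solution of \eqref{split}. Therefore
\[
\dim\ker(A-\la)=\dim\ker H(\la^2),\qquad H(t):=\Pi L+tS\quad\text{on }X .
\]

The operators $H(t)$ are self-adjoint compact perturbations of the identity. By the min-max principle, their eigenvalues below $1$ are continuous in $t$, and strictly increasing because $S$ is positive definite. The operator $H(0)$ has $n$ negative eigenvalues.

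For large $t$, $H(t)$ is positive definite. Otherwise there are $t_m\to\infty$ and unit vectors $e_m$ with
\[
1+t_m\ip{Se_m}{e_m}\leq\ip{Ke_m}{e_m}.
\]
Then $\ip{Se_m}{e_m}\to0$, so $e_m\to0$ weakly. As $K$ is compact, the right-hand side tends to zero, which is absurd.

So each of the $n$ negative eigenvalues of $H(0)$ crosses zero exactly once, and no other eigenvalue vanishes for $t>0$. This proves the proposition.

\subsection{The index and the period}

We prove Proposition~\ref{prop:period}. The map $z\mapsto z^N$ is conformal on the sector. So $q=\g^N$ is a smooth Jordan curve with $q(-\tau)=\overline{q(\tau)}$, and $q([0,T/2])$ lies in the closed upper half-plane. Let $\mu$ be the image under $q$ of the measure $d\tau$ on $[0,T/2]$, regarded as a measure on the Riemann sphere. Its mass is $T/2>8\pi k$. By Lemma~\ref{lem:measure}, there is a space $E$ of smooth functions on the sphere, of dimension $k+1$, such that
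\[
\int|\nabla f|^2<\int f^2\,d\mu\qquad\text{for all }0\neq f\in E .
\]
Restrict $f$ to the upper half-plane, let $\widetilde f$ be its even extension across the real axis, and put $g=\widetilde f\circ q$. Then $g$ is even. By conformal invariance of the Dirichlet integral,
\begin{equation}\label{rayleigh}
\int_{\C}|\nabla\widetilde f|^2\leq2\int|\nabla f|^2<2\int f^2\,d\mu=\norm g^2 .
\end{equation}
In particular, $f\mapsto g$ is injective. The functions $g$ with zero mean therefore form a subspace of $X_0$ of dimension at least $k$.

For such a $g\neq0$, let
\[
v(z)=-\frac1{2\pi}\int_0^T\log|z-q(\tau)|\,g(\tau)\,d\tau .
\]
Since $g$ has zero mean, $v$ is harmonic at infinity. It belongs to $H^1$ of the sphere, and $\int\nabla v\cdot\nabla\varphi=\ip g{\varphi\circ q}$ for every $\varphi$ in that space. Taking $\varphi=v$ gives $\int|\nabla v|^2=\ip{Kg}g$. Taking $\varphi=\widetilde f$ and using \eqref{rayleigh} gives
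\[
\norm g^2=\int\nabla v\cdot\nabla\widetilde f<\ip{Kg}g^{1/2}\norm g .
\]
Hence $\ip{Lg}g<0$, and $n_0\geq k$.

\appendix

\section{Classical inequalities}\label{app:classical}

If $D$ is a bounded set of area at most $N\pi$, the velocity generated by $1_D$ satisfies (see \cite[Chapter 8]{MB})
\begin{equation}\label{loglip}
|u|\leq C_N,\qquad |u(x)-u(y)|\leq C_N|x-y|\log\frac e{|x-y|}\quad\text{for }|x-y|\leq1 .
\end{equation}

\begin{theorem}[\cite{GPSY}, Theorem A]\label{thm:rigid}
Let $D$ be a bounded open set with $C^1$ boundary, not necessarily connected, such that $\Psi$ is constant on each component of $\pa D$. If $\Om<0$ or $\Om\geq\frac12$, then $D$ is radial. If $\Om=0$, then $D$ is radial up to a translation.
\end{theorem}

\begin{theorem}[\cite{KNPP}]\label{thm:KNPP}
For every smooth Riemannian metric on the two-sphere, the Laplace eigenvalues $0=\la_0<\la_1\leq\dots$ satisfy $\la_k\cdot\mathrm{Area}\leq8\pi k$.
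\end{theorem}

We need the following version of Theorem~\ref{thm:KNPP} for measures on an arc.

\begin{lemma}\label{lem:measure}
Let $\mu$ be a positive measure on the round sphere, with bounded density with respect to length on a smooth compact arc, and with mass $|\mu|>8\pi k$. Then $\int|\nabla f|^2<\int f^2d\mu$ for all nonzero $f$ in some space of smooth functions of dimension $k+1$.
\end{lemma}

\begin{proof}
The function $\mu_t=e^{t\Delta}\mu$ is smooth and positive, with integral $|\mu|$. Apply Theorem~\ref{thm:KNPP} to the round metric multiplied by $\mu_t$. On the span of its first $k+1$ eigenfunctions,
\[
\int|\nabla f|^2\leq\vartheta\int f^2\mu_t,\qquad \vartheta=\frac{8\pi k}{|\mu|}<1 .
\]
By the trace inequality, $\mu\in W^{-1,3}$, so $\mu_t\to\mu$ in $W^{-1,3}$ as $t\to0$. By the Sobolev and Poincar\'e inequalities,
\[
\norm{f^2}_{W^{1,3/2}}\leq C\norm f_{H^1}^2\leq C\Big(\int|\nabla f|^2+\int f^2d\mu\Big).
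\]
Hence, for small $t$, we have $\int|\nabla f|^2\leq\frac{1+\vartheta}2\int f^2d\mu$ on that span. If the right-hand side vanishes, then so does $f$, by the last display.
\end{proof}

\section{The contour operator}\label{app:contour}

For $\zeta\in H^\sigma(\T)$, $\sigma>\frac32$, and $\ep\in\RR$, define the functions on $\T^2$
\[
Q\zeta=\frac{\zeta(s)-\zeta(s')}{e^{is}-e^{is'}},\qquad P_j=1-\al^j+\ep\big(\zeta(s)-\al^j\zeta(s')\big),\quad 1\leq j\leq N-1 .
\]
We call $(\zeta,\ep)$ \emph{admissible} if none of them vanishes. The condition on $Q\zeta$ means that $\zeta$ is an embedding. For $\ep>0$ and $\g=1/\ep+\zeta$ we have $P_j=\ep(\g(s)-\al^j\g(s'))$. Set
\[
V(\zeta,\ep)(s)=-\frac1{2\pi}\int_\T\Big(\log|\zeta(s)-\zeta(s')|+\sum_{j=1}^{N-1}\al^j\log|P_j|\Big)\zeta'(s')\,ds' .
\]
The velocity of a patch is $u(x)=-\frac1{2\pi}\oint_{\pa D}\log|x-z|\,dz$. So, for a positively oriented curve, $V=u\circ\g$ when $\ep>0$. When $\ep=0$, $V$ is the boundary velocity of the single patch bounded by $\zeta$.

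\begin{lemma}\label{lem:V}
For every $\sigma>\frac32$, the admissible pairs form an open subset of $H^\sigma\times\RR$, and $V$ is real-analytic from this set to $H^{\sigma-1/2}$.
\end{lemma}

\begin{proof}
Up to a sign, $Qe^{ims}$ is a sum of $|m|$ distinct exponentials $e^{i(ks+ls')}$ with $k+l=m-1$ and $|k|,|l|\leq|m|$. Different values of $m$ give disjoint sets of frequencies. Hence $Q:H^\sigma(\T)\to H^{\sigma-1/2}(\T^2)$ is bounded.

The target is a Banach algebra of continuous functions, since $\sigma-\frac12>1$. Its nonvanishing elements form an open set, on which $f\mapsto\log|f|$ is analytic, because $\log|f+h|=\log|f|+\Re\log(1+h/f)$. Integration in $s'$ against $\zeta'$ is a bounded bilinear map $H^{\sigma-1/2}(\T^2)\times L^2(\T)\to H^{\sigma-1/2}(\T)$. This handles the terms with $\log|Q\zeta|$ and $\log|P_j|$. The remaining term, with $\log|e^{is}-e^{is'}|$, equals $\frac12|\pa_s|^{-1}\zeta'$ and is bounded on $H^\sigma$.
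\end{proof}

Now fix a corotating state, with its parametrization $\g(\tau)$. For a nearby curve $\Gamma$, let $\Psi_\Gamma$ be the relative stream function, at the same $\Om$, of the patches bounded by the curves $\al^j\Gamma$. Set
\[
\Vcal(\Gamma)=i\nabla\Psi_\Gamma\circ\Gamma,\qquad \Acal\xi=-\xi_\tau+D\Vcal(\g)\xi .
\]
By Lemma~\ref{lem:V}, $\Vcal$ is analytic from a neighborhood of $\g$ in $H^\sigma$ to $H^{\sigma-1/2}$. Also $\Vcal(\g)=\g_\tau$.

\begin{lemma}\label{lem:lin}
Let $\xi$ be smooth, and let $b$ be smooth and real. The derivative of $\Gamma\mapsto\Psi_\Gamma\circ\Gamma$ at $\g$ in the direction $\xi$ is $Lp\xi$. Moreover,
\[
p\Acal\xi=Ap\xi,\qquad \Acal(b\g_\tau)=-b_\tau\g_\tau .
\]
The same holds for the single unit disk, with $N=1$ and $\Om=0$.
\end{lemma}

\begin{proof}
If $D_\Gamma$ is the interior of $\Gamma$, then
\[
\Psi_\Gamma(x)=\frac1{2\pi}\int_{D_\Gamma}\log|x^N-y^N|\,dy-\frac\Om2|x|^2 .
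\]
Moving the point $x$ contributes $\nabla\Psi\cdot\xi=p\xi$. Moving the domain contributes a single layer potential, which is continuous in $x$ and has density $\xi\cdot\mathbf n\,d\ell=p\xi\,d\tau$. On the curve it equals $-Kp\xi$. This proves the first claim.

Next, we differentiate the identity
\[
\Im\big(\,\overline{(\Vcal(\Gamma)-\Gamma_\tau)}\;\Gamma_\tau\big)=-\pa_\tau(\Psi_\Gamma\circ\Gamma)
\]
at $\Gamma=\g$, where $\Vcal(\g)-\g_\tau=0$. This gives $p\Acal\xi=-\pa_\tau Lp\xi$. Finally, $\Vcal$ commutes with reparametrizations. So $D\Vcal(\g)(b\g_\tau)=b\,\pa_\tau\Vcal(\g)=b\g_{\tau\tau}$, which gives the last identity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CFL} X. Cabr\'e, E. Fontich, R. de la Llave. The parameterization method for invariant manifolds I. \emph{Indiana Univ. Math. J.} 52 (2003), 283--328.

\bibitem{CGP} \'A. Castro, J. G\'omez-Serrano, M. M. G. Pascual-Caballo. Linear instability of a Burgers--Hilbert traveling wave. arXiv:2605.03920.

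\bibitem{Chemin} J.-Y. Chemin. Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels. \emph{Ann. Sci. \'Ecole Norm. Sup.} 26 (1993), 517--542.

\bibitem{CJ} K. Choi, I.-J. Jeong. Stability and instability of Kelvin waves. \emph{Calc. Var. Partial Differential Equations} 61 (2022).

\bibitem{D85} D. G. Dritschel. The stability and energetics of corotating uniform vortices. \emph{J. Fluid Mech.} 157 (1985), 95--134.

\bibitem{D95} D. G. Dritschel. A general theory for two-dimensional vortex interactions. \emph{J. Fluid Mech.} 293 (1995), 269--303.

\bibitem{Gar} C. Garc\'ia. Vortex patches choreography for active scalar equations. \emph{J. Nonlinear Sci.} 31 (2021), Paper No. 75.

\bibitem{GH} C. Garc\'ia, S. V. Haziot. Global bifurcation for corotating and counter-rotating vortex pairs. \emph{Comm. Math. Phys.} 402 (2023), 1167--1204.

\bibitem{GPSY} J. G\'omez-Serrano, J. Park, J. Shi, Y. Yao. Symmetry in stationary and uniformly-rotating solutions of active scalar equations. \emph{Duke Math. J.} 170 (2021), 2957--3038.

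\bibitem{GHS} Y. Guo, C. Hallstrom, D. Spirn. Dynamics near an unstable Kirchhoff ellipse. \emph{Comm. Math. Phys.} 245 (2004), 297--354.

\bibitem{HMW} Z. Hassainia, N. Masmoudi, M. H. Wheeler. Global bifurcation of rotating vortex patches. \emph{Comm. Pure Appl. Math.} 73 (2020), 1933--1980.

\bibitem{HM} T. Hmidi, J. Mateu. Existence of corotating and counter-rotating vortex pairs for active scalar equations. \emph{Comm. Math. Phys.} 350 (2017), 699--747.

\bibitem{HTZ} D. Huang, J. Tong, X. Zheng. Uniformly rotating vortex patches with 90-degree corners. arXiv:2608.13134.

\bibitem{Kamm} J. R. Kamm. \emph{Shape and stability of two-dimensional uniform vorticity regions}. Ph.D. thesis, California Institute of Technology, 1987.

\bibitem{KNPP} M. Karpukhin, N. Nadirashvili, A. V. Penskoi, I. Polterovich. An isoperimetric inequality for Laplace eigenvalues on the sphere. \emph{J. Differential Geom.} 118 (2021), 313--333.

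\bibitem{LLZ} S. Liao, Z. Lin, H. Zhu. On the stability and instability of Kelvin--Stuart cat's-eye flows. arXiv:2304.00264.

\bibitem{LZ} Z. Lin, C. Zeng. Separable Hamiltonian PDEs and turning point principle for stability of gaseous stars. \emph{Comm. Pure Appl. Math.} 75 (2022), 2511--2572.

\bibitem{Loj} S. \L ojasiewicz. Triangulation of semi-analytic sets. \emph{Ann. Scuola Norm. Sup. Pisa} 18 (1964), 449--474.

\bibitem{LWZ} Y. Long, Y. Wang, C. Zeng. Concentrated steady vorticities of the Euler equation on 2-d domains and their linear stability. \emph{J. Differential Equations} 266 (2019), 6661--6701.

\bibitem{Love} A. E. H. Love. On the stability of certain vortex motions. \emph{Proc. London Math. Soc.} 25 (1893), 18--42.

\bibitem{LW} P. Luzzatto-Fegiz, C. H. K. Williamson. Stability of conservative flows and new steady-fluid solutions from bifurcation diagrams exploiting a variational argument. \emph{Phys. Rev. Lett.} 104 (2010), 044504.

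\bibitem{MB} A. J. Majda, A. L. Bertozzi. \emph{Vorticity and Incompressible Flow}. Cambridge University Press, 2002.

\bibitem{Plot} P. I. Plotnikov. Nonuniqueness of solutions of the problem of solitary waves and bifurcation of critical points of smooth functionals. \emph{Math. USSR-Izv.} 38 (1992), 333--357.

\bibitem{Saf} P. G. Saffman. The superharmonic instability of finite-amplitude water waves. \emph{J. Fluid Mech.} 159 (1985), 169--174.

\bibitem{SS} P. G. Saffman, R. Szeto. Equilibrium shapes of a pair of equal uniform vortices. \emph{Phys. Fluids} 23 (1980), 2339--2342.

\bibitem{Kelvin} W. Thomson (Lord Kelvin). On maximum and minimum energy in vortex motion. \emph{Nature} 22 (1880), 618--620.

\bibitem{Tur} B. Turkington. Corotating steady vortex flows with $N$-fold symmetry. \emph{Nonlinear Anal.} 9 (1985), 351--369.

\bibitem{Wan86} Y.-H. Wan. The stability of rotating vortex patches. \emph{Comm. Math. Phys.} 107 (1986), 1--20.

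\bibitem{Wan88} Y.-H. Wan. Desingularizations of systems of point vortices. \emph{Physica D} 32 (1988), 277--295.

\end{thebibliography}

\end{document}
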